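\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{cite,amsmath,amssymb}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Ccap}{\mathsf{C}}
\newcommand{\D}{\mathcal{D}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}

\title{On the Uncomputability of the Capacity of the Two-Base-Station Gaussian Uplink C-RAN and the Three-Node MIMO Relay Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the capacity of the Gaussian multiple-input multiple-output (MIMO) uplink cloud radio access network (C-RAN), in which base-stations (BSs) reach a central processor over digital fronthaul links. With one BS the capacity is elementary. This paper shows that with one user and two BSs it is uncomputable. Given rational channel matrices, power and fronthaul capacities, no algorithm finds the capacity to within one bit, or to within any computable gap that is sublinear in the number of antennas. The same holds for the three-node Gaussian MIMO relay channel. Consequently, the known linear-gap approximations are order-optimal among all computable approximations, and compress-and-forward over blocks of any computably bounded length is suboptimal. The joint optimization of the single-letter input and quantization covariances, with time-sharing, is also shown to be NP-hard. The proof has two parts. The first is a converse, valid for all codes, under which Gaussian input and Gaussian quantization over blocks are optimal to second order when one BS is weak. The second shows that the quantization matrix of this single BS can encode a quantum coloring of an arbitrary graph.
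\end{abstract}

\section{Introduction}

In the uplink of a cloud radio access network (C-RAN), base-stations (BSs) describe their received signals to a central processor (CP) over fronthaul links of finite capacity, and the CP decodes the user messages. The standard strategy is compress-and-forward. For the Gaussian multiple-input multiple-output (MIMO) model, Zhou, Xu, Yu and Chen~\cite{ZXYC} show that Gaussian quantization is optimal within this strategy when the input is Gaussian, that the best quantizer then solves a convex program, and that the resulting rate is within a gap of capacity that is linear in the number of antennas.

The questions behind these results remain open. What is the capacity? Which input and which BS operations achieve it? Can the input and the quantizers be optimized together? This paper shows that, for the MIMO model, these questions have no algorithmic answer. The obstruction already occurs with one user, two BSs and independent white Gaussian noises. It persists when one fronthaul link is unlimited, in which case the network is a three-node relay channel.

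The source of the difficulty is the joint design of input and quantization. When power and fronthaul are both scarce, the user and a BS should concentrate them on a common subspace. Over a block of channel uses, different spatial directions can be given different subspaces of the time axis. If the projections onto these subspaces commute, the scheme is ordinary time-sharing. But they need not commute, and the best noncommuting arrangement cannot be computed.

\subsection{Related Work}

The compress-and-forward rates for the uplink C-RAN are due to Sanderovich et al.~\cite{SSSK,SSPS}. They are optimal when the BSs are oblivious of the codebooks and the codewords are drawn symbol by symbol~\cite{AZCS}. Without this restriction, capacity is known to within a linear gap~\cite{ADT,NNC,ZXYC,GHK}. Courtade and \"Ozg\"ur~\cite{CO} ask whether the gap to the cut-set bound can be made sublinear, and Wu and \"Ozg\"ur~\cite{WO} show that it cannot. This leaves open a sublinear gap to some better bound. Bounds that improve on the cut-set bound are known for the relay channel~\cite{WBO,LO,EGN,BWO} and for the two-BS network~\cite{WOPS,GLL}. They do not meet the known inner bounds in general.

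Undecidability results are known for other models, including network coding~\cite{Li}, channels with memory~\cite{BSP}, and certain quantum capacities~\cite{BMZ}. Nonlocal games are used in~\cite{LALS} to prove hardness for discrete multiple-access channels. These constructions encode the hard problem in a combinatorial network or in a designed transition law. Here the channel is classical, memoryless and linear, and it carries one message.

Several ingredients of this paper come from earlier work. The undecidable problem is quantum graph coloring~\cite{CM,Harris}, whose hardness rests on $\mathsf{MIP}^*=\mathsf{RE}$~\cite{MIP}. Its formulation as a packing of projections follows the literature on independent set games; see~\cite{MSSV}. Transport inequalities appear in relay converses in~\cite{BWO}, splitting of the relay noise in~\cite{LO}, and triangular transport in entropy inequalities in~\cite{Tal,Rioul}. The quantizer is parameterized as in~\cite{ZXYC}, the low-power expansion is in the spirit of~\cite{Verdu}, and the gap is amplified by parallel copies as in~\cite{CO}. Gains from non-scalar covariances over an extended channel are known for interference channels~\cite{CJW}. The new steps are the converse of Theorem~\ref{thm:converse} and the encoding of a graph in one quantization matrix in Appendix~\ref{app:matrix}.

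\subsection{Main Contributions}

\begin{itemize}
\item The capacity of the Gaussian MIMO uplink C-RAN with one user and two BSs is uncomputable, even to within a computable sublinear gap. So is the capacity of the three-node Gaussian MIMO relay channel.
\item No computable bound on the block length makes compress-and-forward optimal, even with arbitrary input and quantization distributions. At block length one, its optimization is NP-hard.
\item When one BS is weak and the power is low, every code obeys the second-order rate expression of block Gaussian compress-and-forward. The error term is uniform in the block length.
\end{itemize}

\subsection{Paper Organization and Notation}

Section~\ref{sec:model} gives the model and the achievable rates. Section~\ref{sec:main} states the uncomputability results. Section~\ref{sec:gauss} analyzes networks with a weak BS. Section~\ref{sec:concl} concludes, and the appendices contain the reduction.

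Notation: Rates are in nats. The symbols $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ denote the Euclidean, operator and Frobenius norms. At block length $n$, an $M\times M$ matrix $A$ acts on $\R^M\otimes\R^n$ as $A\otimes I_n$. For matrices on $\R^n$ or on $\R^M\otimes\R^n$, put $\tau(A)=\frac1n\tr A$ and $\|A\|_2^2=\tau(A^\T A)$. The term $O(x)$ is bounded, in absolute value or operator norm, by an absolute constant times $x$.

\section{Achievable Rates for Uplink C-RAN}\label{sec:model}

\subsection{Channel Model}

One user and two BSs each have $M$ antennas. BS $\ell$ receives
\begin{equation}
Y_\ell=H_\ell X+Z_\ell,\qquad \ell=1,2,
\end{equation}
where $H_\ell\in\R^{M\times M}$, and $Z_1,Z_2$ are independent standard Gaussian vectors, independent over time. In a code of length $n$, the codeword $X\in\R^{Mn}$ satisfies $\E|X|^2\le nP$. BS $\ell$ maps its received block to an index $W_\ell$ taking at most $e^{nC_\ell}$ values, and the CP decodes from $(W_1,W_2)$. The BSs know the codebook and may apply any map. The capacity $\Ccap$ is the supremum of the rates achievable with vanishing error probability. A network is \emph{rational} if $H_1,H_2,P,C_1,C_2$ are rational.

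A complex channel with real coefficients amounts to two uses of a real one, so the results also apply to the complex model of~\cite{ZXYC}. The \emph{$k$-fold network} has channel matrices $I_k\otimes H_\ell$, power $kP$ and fronthaul capacities $kC_\ell$. One use of it is $k$ uses of the original network, so its capacity is $k\Ccap$.

\subsection{Achievable Rates for Compress-and-Forward over Blocks}

Treat $n$ channel uses as one symbol. Let $R_n$ be the supremum of the rates $R$ satisfying
\begin{align}
I(Y_\ell;\hat Y_\ell|X,Q)&\le nC_\ell, &&\ell=1,2,\label{eq:cf1}\\
nR&\le\sum_{\ell\in\mathcal S}\big[nC_\ell-I(Y_\ell;\hat Y_\ell|X,Q)\big]+I(X;\hat Y_{\mathcal S^c}|Q), &&\mathcal S\subseteq\{1,2\},\label{eq:cf2}
\end{align}
for a finite time-sharing variable $Q$ and distributions $p(x|q)$, $p(\hat y_1|y_1,q)$, $p(\hat y_2|y_2,q)$ with $\E|X|^2\le nP$. Let $R_n^G$ be the same supremum over inputs and quantizers that are Gaussian given $Q$.

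\begin{prop}[\cite{SSSK,SSPS,ZXYC}]\label{prop:cf}
For every $n$, $R_n^G\le R_n\le\Ccap$. If $I(Y_\ell;\hat Y_\ell|Q)\le nC_\ell$ for both $\ell$, then $R=\frac1nI(X;\hat Y_1,\hat Y_2|Q)$ satisfies \eqref{eq:cf1}--\eqref{eq:cf2}.
\end{prop}

\section{Uncomputability of Capacity}\label{sec:main}

\subsection{Networks with One User and Two Base-Stations}

With one BS, decode-and-forward achieves the minimum of the fronthaul capacity and the MIMO channel capacity. The next theorem shows that this is the only number of BSs for which capacity is computable.

\begin{thm}\label{thm:main}
There is an algorithm that maps every Turing machine to a rational network with one user and two BSs, together with a rational number $R$, such that
\[
\Ccap\ge R+1\ \text{ if the machine halts},\qquad \Ccap\le R\ \text{ otherwise}.
\]
Both statements remain true if $C_1$ is replaced by $\infty$.
\end{thm}
\begin{IEEEproof}
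See Appendix~\ref{app:main}.
\end{IEEEproof}

The proof proceeds as follows. Section~\ref{sec:gauss} reduces the capacity of a family of networks, to second order, to an optimization over the quantization matrix $B$ of BS 2. The gain is quadratic in $B$, and the fronthaul cost is $-\tau(\log(I-B))$. The channel matrices are chosen so that the gain almost cancels the first two terms of the cost. With $B=\beta\Theta$ and $\beta$ small, the leading term that remains is a multiple of
\[
-\|\Theta^{3/2}-S\Theta^{1/2}\|_2^2,
\]
where $S$ is a nonsymmetric matrix that can be chosen freely. This term vanishes exactly when $\Theta^2=S\Theta$. If $S$ has unit eigenvectors $u_i$ with distinct positive eigenvalues $x_i$, the solutions are $\Theta=\sum_ix_iu_iu_i^\T\otimes\Pi_i$, where the $\Pi_i$ are projections and $\Pi_i\Pi_j=0$ whenever $i\ne j$ and $\langle u_i,u_j\rangle\ne0$. The inner products of the $u_i$ can describe any graph. Spending the whole fronthaul budget without loss is then a quantum coloring problem.

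\subsection{Consequences for Capacity Bounds and for Compress-and-Forward}

The following corollaries are proved in Appendix~\ref{app:cor}.

\begin{cor}\label{cor:gap}
Let $f$ be a computable integer-valued function with $f(M)/M\to0$. No algorithm approximates the capacity of all rational two-BS networks to within $f(M)$. Moreover, no algorithm lists, for every such network, upper bounds whose infimum is the capacity.
\end{cor}

For this model, \cite[Theorem 3]{ZXYC} gives a gap of $3M$ bits per complex dimension. Its order cannot be improved by any inner and outer bounds that can be evaluated. In particular, there is no capacity formula that can be evaluated to arbitrary accuracy, such as an optimization of log-determinants over a computably bounded number of covariance matrices.

\begin{cor}\label{cor:relay}
Theorem~\ref{thm:main} and Corollary~\ref{cor:gap} also hold for the three-node Gaussian MIMO relay channel, that is, the relay channel of~\cite{CEG} with linear gains and independent Gaussian noises.
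\end{cor}

\begin{cor}\label{cor:cf}
(a) For every computable function $f$, there is a rational two-BS network with $R_n\le\Ccap-1$ for all $n\le f(M)$. (b) There is a constant $a$ such that computing $R_1$, or $R_1^G$, to within $M^{-a}$ is NP-hard.
\end{cor}

Part (b) concerns the joint optimization of input and quantization covariances left open in~\cite{ZXYC}, with time-sharing and power control allowed.

\section{Uplink C-RAN with Gaussian Input and Gaussian Quantization}\label{sec:gauss}

This section considers the networks
\begin{equation}\label{eq:family}
H_1=(\eta I+\eta^2A)^{1/2},\qquad H_2=\eta H,
\end{equation}
where $A$ and $H$ are symmetric, $\frac12I\preceq A\preceq2I$ and $0\preceq H\preceq2I$. Throughout, $0<\eta\le\eta_0$ for a sufficiently small absolute constant $\eta_0$. For an $Mn\times Mn$ matrix $0\preceq B\prec I$, define
\[
J(B)=A+HBH,\qquad c(B)=-\tau(\log(I-B)).
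\]
Note that $\frac12I\preceq J(B)\preceq6I$.

\subsection{Achievable Rates under Gaussian Input and Gaussian Quantization}

\begin{prop}\label{prop:ach}
Let $0\preceq B\prec I$ and $s=(P-\tau(J(B)))/M$. If $|s|\le\frac12$, $C_1\ge M/\eta$ and $2C_2\ge c(B)+26M\eta^2$, then
\[
R_n^G\ge\frac\eta2P+\frac{\eta^2}4\big[\tau(J(B)^2)-Ms^2\big]-O(M\eta^3).
\]
\end{prop}
\begin{IEEEproof}
Write $J=J(B)$. Let $X$ be Gaussian with covariance $K=J+sI$, so that $\tau(K)=P$ and $0\preceq K\preceq\frac{13}2I$. With independent standard Gaussian $N,N'$, put
\[
\hat Y_1=Y_1+\eta N,\qquad \hat Y_2=B^{1/2}Y_2+(I-B)^{1/2}N'.
\]
Then $I(Y_1;\hat Y_1)\le\frac{Mn}2\log(1+2\eta^{-2})\le nC_1$, and
\[
I(Y_2;\hat Y_2)=I(Y_2;\hat Y_2|X)+I(X;\hat Y_2)\le\tfrac n2c(B)+13Mn\eta^2\le nC_2.
\]
By Proposition~\ref{prop:cf}, the rate $\frac1{2n}\log\det(I+K\tilde J)$ is achievable, where
\[
\tilde J=\frac{\eta I+\eta^2A}{1+\eta^2}+\eta^2HBH=\eta I+\eta^2J+O(\eta^3).
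\]
This rate equals $\frac\eta2P+\frac{\eta^2}4\tau(2KJ-K^2)+O(M\eta^3)$, and $2KJ-K^2=J^2-s^2I$.
\end{IEEEproof}

\subsection{Second-Order Optimality among All Codes}

The converse uses two standard facts about Gaussian measures.

\begin{lemma}\label{lem:tal}
Let $Z$ be a real random variable with finite variance and finite differential entropy. Let $G$ be the standard Gaussian variable obtained from $Z$ by the quantile transform. Then $\E[ZG]\ge e^{h(Z)}/\sqrt{2\pi e}$.
\end{lemma}
\begin{IEEEproof}
Talagrand's inequality~\cite{Tal} gives $\E(aZ-G)^2\le2D(P_{aZ}\|P_G)$ for all $a>0$. This rearranges to $a\E[ZG]\ge1+\log a+h(Z)-h(G)$. Take $a=e^{h(G)-h(Z)}$.
\end{IEEEproof}

\begin{lemma}[{Hermite contraction, \cite[Ch.~4]{Janson}}]\label{lem:herm}
Let $\xi,\xi'$ be jointly Gaussian standard vectors with $\|\E[\xi'\xi^\T]\|\le\rho$. Let $f$ be a square-integrable vector function whose Hermite expansion has no terms of degree below $j$. Then $\E\big|\E[f(\xi)|\xi']\big|^2\le\rho^{2j}\,\E|f(\xi)|^2$.
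\end{lemma}

The next theorem places no restriction on the input or on the operation of BS 2.

\begin{thm}\label{thm:converse}
Consider $n$ uses of the network \eqref{eq:family}. Let $X$ be any input with $p=\frac1n\E|X|^2<\infty$. Let $W$ be any randomized function of $Y_2$ with $I(Y_2;W|X)<\infty$. Then there is a random matrix $0\preceq B\prec I$ such that
\begin{align}
\E\,c(B)&\le\tfrac2nI(Y_2;W|X),\label{eq:cost}\\
\tfrac1nI(X;Y_1,W)&\le\frac\eta2p+\frac{\eta^2}4\E\,\tau(J(B)^2)+O\big(\eta^{9/4}(M+p)\big).\label{eq:conv}
\end{align}
\end{thm}

\begin{IEEEproof}
Write $Y=Y_2$, $Z=Z_2$, $d=Mn$, $\epsilon=\eta^{1/4}$ and $\eta'=(1-3\epsilon)\eta$.

\emph{Step 1: Splitting the output of BS 1.} An observation of precision $\Lambda\succeq0$ is $\Lambda X+\Lambda^{1/2}N$, with $N$ an independent standard Gaussian vector. Precisions of conditionally independent observations add. Hence $Y_1$ may be replaced by five observations $V_1,\dots,V_5$ of precisions $\epsilon\eta I$, $\epsilon\eta I$, $\epsilon\eta I$, $\eta'I$ and $\eta^2A$. Denote their noises by $N_1,\dots,N_5$. Put
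\[
U=(V_1,V_2),\qquad K=\cov(X|U,V_3),\qquad \Delta=\E\big|\E[X|U,V_3]\big|^2,\qquad g=\E[X|U,Y].
\]
Then $\E\tr K=np-\Delta$. Since $\eta^2H^2\preceq\epsilon\eta I$, the output $Y$ is a degraded version of $V_3$, and so
\begin{equation}\label{eq:g}
\E|g|^2\le\Delta.
\end{equation}
The variables $W,V_1,\dots,V_5$ are conditionally independent given $X$. The chain rule and the Gaussian maximum entropy bound therefore give
\begin{align}
I(X;Y_1,W)&\le I(X;U,V_3)+I(X;V_4|U,V_3)+I(X;V_5|U,V_3)+I(X;W|U)\nonumber\\
&\le\frac{3\epsilon\eta}2np+\frac12\E\log\det(I+\eta'K)+\frac{\eta^2}2\E\tr(AK)+I(X;W|U).\label{eq:split}
\end{align}

\emph{Step 2: Construction of $B$.} Write $Z=\sqrt\epsilon Z'+\sqrt{1-\epsilon}Z''$ with independent standard Gaussian $Z',Z''$, and put $Y'=\eta HX+\sqrt\epsilon Z'$. The Markov chain $X\to Y'\to Y\to W$ gives
\begin{equation}\label{eq:rate}
I(Z'';Y',W)=I(Y;W|Y')\le I(Y;W|X).
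\end{equation}
In particular, $Z''$ has a conditional density given $(Y',W)$.

For $i=1,\dots,d$, let $G_i$ be the standard Gaussian variable obtained from $Z''_i$ by the conditional quantile transform given $(Z''_{<i},Y',W)$. Then $G_i$ is independent of $(Z''_{<i},Y',W)$. So $G$ is a standard Gaussian vector independent of $(Y',W)$. Given $Y'$, the triple $(Z'',W,G)$ is independent of $(X,Z',U)$. Therefore
\begin{equation}\label{eq:indep}
G\text{ is independent of }(X,Z',U,W).
\end{equation}

Define
\[
F(Y')=\E[Z''G^\T|Y'],\qquad \bar F=\E[F(Y')|X],\qquad \hat F=\E[F(Y')|V_1]=\E[\bar F|V_1].
\]
The matrix $F(Y')$ is lower triangular, because $G_j$ is independent of $(Z''_{<j},Y')$. Its norm is at most one, because $Z''$ and $G$ are both standard given $Y'$. The averages $\bar F$ and $\hat F$ inherit both properties. Apply Lemma~\ref{lem:tal} conditionally on $(Z''_{<i},Y',W)$, and then Jensen's inequality. The diagonal entries are positive, and
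\[
\E\log\hat F_{ii}\ge\E\log F(Y')_{ii}\ge h(Z''_i|Z''_{<i},Y',W)-\tfrac12\log(2\pi e).
\]
Summing over $i$ and using \eqref{eq:rate} gives $\E\log\det\hat F\ge-I(Y;W|X)$. Hence
\[
B=I-\hat F\hat F^\T
\]
satisfies $0\preceq B\prec I$ and \eqref{eq:cost}. It is a function of $V_1$.

Next, $V_1$ almost determines $\bar F$. We have $HV_1/\epsilon=\eta HX+\sqrt{\eta/\epsilon}\,HN_1$. Add independent Gaussian noise of covariance $\epsilon I-(\eta/\epsilon)H^2\succeq0$ to obtain $\tilde Y$. Given $X$, the vector $\tilde Y$ has the law of $Y'$, and the cross-covariance of its standardized noise with $N_1$ has squared norm at most $4\eta/\epsilon^2$. The matrix $\E[F(\tilde Y)|X,V_1]$ is a function of $V_1$ alone, and its mean given $X$ is $\bar F$. By Lemma~\ref{lem:herm} with $j=1$, its mean squared Frobenius distance from $\bar F$ is at most $4\eta d/\epsilon^2$. Since $\hat F$ is the best approximation of $\bar F$ by a function of $V_1$,
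\begin{equation}\label{eq:Fhat}
\E\|\bar F-\hat F\|_F^2\le4\eta d/\epsilon^2.
\end{equation}

\emph{Step 3: A variational bound.} We have
\[
I(X;W|U)=I(X;Y|U)-I(X;Y|W,U),\qquad I(X;Y|U)\le\tfrac{\eta^2}2\E|HX|^2.
\]
Draw $G^*$ from the conditional law of $G$ given $(Y,W,U)$, conditionally independently of $X$. By \eqref{eq:indep}, $G^*$ is standard Gaussian and independent of $(W,U)$. Let $\theta=\eta\hat F^\T HX$. Data processing and the Donsker--Varadhan inequality give
\[
I(X;Y|W,U)\ge I(X;G^*|W,U)=\E\,D\big(P_{G^*|X,W,U}\,\|\,\mathcal N(0,I)\big)\ge\E\langle\theta,G^*\rangle-\tfrac12\E|\theta|^2.
\]
Now $\E[X|Y,W,U]=g$, and $(G^*,Y,W,U)$ has the law of $(G,Y,W,U)$. So $\E\langle\theta,G^*\rangle=\eta\E\langle\hat F^\T Hg,G\rangle$, and
\begin{equation}\label{eq:var}
I(X;W|U)\le\frac{\eta^2}2\E\big[|HX|^2+|\hat F^\T HX|^2\big]-\eta\,\E\langle\hat F^\T Hg,G\rangle.
\end{equation}

\emph{Step 4: Linearization.} The posterior of $X$ given $(U,Y)$ depends on $(V_2,Y)$ only through
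\[
V_2+\eta HY=\Lambda X+\xi,\qquad \Lambda=\epsilon\eta I+\eta^2H^2,\qquad \xi=\sqrt{\epsilon\eta}\,N_2+\eta HZ\sim\mathcal N(0,\Lambda).
\]
Condition on $(X,V_1)$. Then $g$ is a smooth function of $\xi$, and its Jacobian is the integrable matrix $\cov(X|U,Y)$. Put $\Sigma=\E[\cov(X|U,Y)\,|\,X,V_1]$. By Gaussian integration by parts, the degree-one Hermite term of $g$ is $\Sigma\xi$. By \eqref{eq:g},
\begin{equation}\label{eq:Sigma}
\epsilon\eta\,\E\|\Sigma\|_F^2\le\E|\Sigma\xi|^2\le\Delta.
\end{equation}
The cross-covariance of $\Lambda^{-1/2}\xi$ and $Z$ has squared norm at most $4\eta/\epsilon$. Lemma~\ref{lem:herm} with $j=2$ gives
\begin{equation}\label{eq:lin}
\E[g|X,V_1,Z]=\E[g|X,V_1]+\eta\Sigma HZ+r,\qquad \E|r|^2\le(4\eta/\epsilon)^2\Delta.
\end{equation}

The noise $N_2$ is independent of $(X,V_1,Z,G)$, so \eqref{eq:lin} may be substituted for $g$ in \eqref{eq:var}. By \eqref{eq:indep}, the first term of \eqref{eq:lin} contributes zero, and $\E[ZG^\T|X,V_1]=\sqrt{1-\epsilon}\,\bar F$. Thus
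\begin{align*}
\E\langle\hat F^\T Hg,G\rangle&\ge\eta\sqrt{1-\epsilon}\;\E\tr(\hat F^\T H\Sigma H\bar F)-\frac{8\eta}\epsilon\sqrt{\Delta d}\\
&\ge\eta\sqrt{1-\epsilon}\;\E\tr(\hat F^\T H\Sigma H\hat F)-16\eta\,\epsilon^{-3/2}\sqrt{\Delta d},
\end{align*}
where the second line uses \eqref{eq:Fhat}, \eqref{eq:Sigma} and the Cauchy--Schwarz inequality. Since $\hat F$ is a function of $V_1$,
\begin{align*}
\E\tr(\hat F^\T H\Sigma H\hat F)&=\E|\hat F^\T H(X-g)|^2\ge\E|\hat F^\T HX|^2-4\Delta,\\
\E\big[|HX|^2-|\hat F^\T HX|^2\big]&=\E[X^\T HBHX]\le\E\tr(HBHK)+4\Delta.
\end{align*}
Replacing $\sqrt{1-\epsilon}$ by one costs at most $4\eta^2\epsilon np$ in \eqref{eq:var}. Therefore
\begin{equation}\label{eq:relay}
I(X;W|U)\le\frac{\eta^2}2\E\tr(HBHK)+6\eta^2\Delta+4\eta^2\epsilon np+16\eta^2\epsilon^{-3/2}\sqrt{\Delta d}.
\end{equation}

\emph{Step 5: Eliminating $K$ and $\Delta$.} Let $\Psi=\eta^2J(B)/\eta'\prec I$. Apply the inequality $\log\det E\le\tr E-d$ to $E=(I-\Psi)^{1/2}(I+\eta'K)(I-\Psi)^{1/2}$. This gives
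\begin{align*}
\log\det(I+\eta'K)+\eta^2\tr(J(B)K)&\le\eta'\tr K-\log\det(I-\Psi)-\tr\Psi\\
&=\eta'\tr K+\frac{\eta^2}2\tr J(B)^2+O(\eta^2\epsilon d).
\end{align*}
Insert this and \eqref{eq:relay} in \eqref{eq:split}, and use $\E\tr K=np-\Delta$. The first-order terms in $p$ add up to $\frac\eta2np$. The terms in $\Delta$ are
\[
-\frac{\eta'}2\Delta+6\eta^2\Delta+16\eta^2\epsilon^{-3/2}\sqrt{\Delta d}\le-\frac\eta4\Delta+16\eta^2\epsilon^{-3/2}\sqrt{\Delta d}\le256\,\eta^3\epsilon^{-3}d.
\]
Since $\eta^3\epsilon^{-3}=\eta^2\epsilon=\eta^{9/4}$, this proves \eqref{eq:conv}.
\end{IEEEproof}

Both \eqref{eq:cost} and \eqref{eq:conv} are preserved under averaging. They therefore also hold conditionally on a time-sharing variable $Q$.

\section{Conclusion}\label{sec:concl}

This paper shows that the capacity of the Gaussian MIMO uplink C-RAN becomes uncomputable as soon as there are two BSs, and that the same is true of the three-node Gaussian MIMO relay channel. In the networks constructed here, Gaussian input, Gaussian quantization and successive decoding are adequate to the order that matters. What cannot be determined is the covariance structure across the block. The number of antennas grows with the Turing machine, so the results leave open the networks with a fixed number of antennas, including the scalar relay and diamond channels.

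\appendices

\section{Quantum Colorings}\label{app:color}

Let $\mathcal G$ be a finite simple graph with $\nu$ vertices. A \emph{coloring of dimension $n$} assigns to each vertex $v$ three $n\times n$ orthogonal projections $\Pi_{v,1},\Pi_{v,2},\Pi_{v,3}$ with sum $I$. The \emph{defect} of an edge $vw$ is $\sum_{a=1}^3\tau(\Pi_{v,a}\Pi_{w,a})$. Viewing $\mathbb C^n$ as $\R^{2n}$ preserves defects, so it suffices to consider real projections. For a constant $\epsilon_0$, consider two properties.
\begin{itemize}
\item[(Y)] There are colorings in which the defects of all edges are arbitrarily small.
\item[(N$_n$)] Every real coloring of dimension $n$ has an edge with defect at least $\epsilon_0$.
\end{itemize}

\begin{prop}[Culf and Mastel~\cite{CM}; see also Harris~\cite{Harris}]\label{prop:CM}
There are a rational constant $\epsilon_0\in(0,1]$ and an algorithm that maps every Turing machine to a graph $\mathcal G$ with the following property. If the machine halts, then (Y) holds. Otherwise, (N$_n$) holds for every $n$.
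\end{prop}

The result in~\cite{CM} bounds the average defect under a distribution on the edges, which implies the form above. Fix this $\epsilon_0$, and put $\gamma=\epsilon_0/363$ and $M=3\nu$.

The \emph{conflict graph} has the $M$ vertices $(v,a)$, numbered $1,\dots,M$. It joins $(v,a)$ to $(v,a')$ for $a\ne a'$, and $(v,a)$ to $(w,a)$ for each edge $vw$ of $\mathcal G$. Let $\mathcal E$ be its edge set and $\Omega$ its adjacency matrix. The next proof uses a standard rounding argument; see~\cite{KPS}.

\begin{lemma}\label{lem:pack}
If (N$_n$) holds, then all real $n\times n$ matrices $0\preceq T_i\preceq I$ satisfy
\[
\sum_{i=1}^M\tau(T_i)\le\nu-\gamma+3\sum_{ij\in\mathcal E}\tau(T_iT_j).
\]
\end{lemma}
\begin{IEEEproof}
The inequality is affine in each $T_i$ separately, so we may assume that all $T_i$ are projections. Let $\sigma=\nu-\sum_i\tau(T_i)+3\sum_{ij\in\mathcal E}\tau(T_iT_j)$. Expanding the squares shows that
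\[
\sigma=\sum_v\Big\|\sum_aT_{v,a}-I\Big\|_2^2+\sum_v\sum_{a<a'}\|T_{v,a}T_{v,a'}\|_2^2+3\sum_{vw}\sum_a\|T_{v,a}T_{w,a}\|_2^2.
\]
Hence each norm on the right is at most $\sqrt\sigma$.

For each $v$, let $T'=(I-T_{v,1})T_{v,2}(I-T_{v,1})$, so that $\|T'-T_{v,2}\|_2\le2\sqrt\sigma$. Put $\Pi_{v,1}=T_{v,1}$, let $\Pi_{v,2}$ be the spectral projection of $T'$ on $(\frac12,1]$, and put $\Pi_{v,3}=I-\Pi_{v,1}-\Pi_{v,2}$. This is a coloring. The projection $\Pi_{v,2}$ is a nearest projection to $T'$ in $\|\cdot\|_2$. So $\|\Pi_{v,2}-T_{v,2}\|_2\le4\sqrt\sigma$, and then $\|\Pi_{v,3}-T_{v,3}\|_2\le5\sqrt\sigma$. Thus $\|\Pi_{v,a}\Pi_{w,a}\|_2\le11\sqrt\sigma$ on every edge, and every defect is at most $363\sigma$. By (N$_n$), $\sigma\ge\gamma$.
\end{IEEEproof}

\section{Encoding a Graph in One Quantization Matrix}\label{app:matrix}

Let $u_1,\dots,u_M$ be the columns of $L=(I+\Omega/(2M))^{1/2}$. They are unit vectors. For $i\ne j$, the inner product $\langle u_i,u_j\rangle$ equals $1/(2M)$ if $ij\in\mathcal E$ and zero otherwise. Also $\frac12I\preceq L^2\preceq\frac32I$. Define
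\[
\zeta=\frac\gamma{4\nu},\qquad x_i=1+\frac{\zeta i}M,\qquad \rho=\frac\zeta{2M},\qquad \kappa=\frac{300M^3}{\rho^2},\qquad S=L\,\mathrm{diag}(x_1,\dots,x_M)\,L^{-1}.
\]
Then $Su_i=x_iu_i$ and $\|S\|\le2$. For a matrix $\Theta\succeq0$ on $\R^M\otimes\R^n$, put
\begin{equation}\label{eq:D}
\D(\Theta)=\|\Theta^{3/2}-S\Theta^{1/2}\|_2^2=\tau\big(\Theta^3-\Theta^2(S+S^\T)+\Theta S^\T S\big).
\end{equation}
If $y$ runs over an orthonormal eigenbasis of $\Theta$, with eigenvalues $x(y)$, then
\begin{equation}\label{eq:Deig}
\D(\Theta)=\frac1n\sum_yx(y)\,\big|(x(y)I-S)y\big|^2.
\end{equation}

\begin{lemma}\label{lem:gadget}
\begin{itemize}
\item[(a)] If (Y) holds, there are matrices $0\preceq\Theta\preceq2I$ with $\tau(\Theta)\ge\nu$ and $\D(\Theta)$ arbitrarily small.
\item[(b)] If (N$_n$) holds, every $\Theta\succeq0$ on $\R^M\otimes\R^n$ satisfies $\tau(\Theta)\le\nu-\gamma/2+\kappa\D(\Theta)$.
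\item[(c)] Every $\Theta\succeq0$ satisfies $\tau(\Theta^2+\Theta^3)\le80M+8\D(\Theta)$.
\end{itemize}
\end{lemma}
\begin{IEEEproof}
(a) Given a coloring, let $\Theta=\sum_ix_iu_iu_i^\T\otimes\Pi_i$. Then $\tau(\Theta)\ge\sum_i\tau(\Pi_i)=\nu$ and $0\preceq\Theta\preceq(1+\zeta)L^2\preceq2I$. Moreover,
\[
\Theta^2-S\Theta=\sum_{i\ne j}x_ix_j\langle u_i,u_j\rangle\,u_iu_j^\T\otimes\Pi_i\Pi_j,
\]
which tends to zero in $\|\cdot\|_2$ with the defects. The claim follows from $\D(\Theta)=\tau\big((\Theta^2-S\Theta)(\Theta-S^\T)\big)$ and the Cauchy--Schwarz inequality.

(b) The intervals $(x_i-\rho,x_i+\rho)$ are disjoint and lie in $[\frac12,1+2\zeta]$. Let $E_i$ be the spectral projection of $\Theta$ on the $i$th interval, and let $E_0=I-\sum_{i\ge1}E_i$. For $i\ge1$ put
\[
P_i=u_iu_i^\T\otimes I,\qquad e_i=\|(I-P_i)E_i\|_2^2,\qquad T_i=(u_i^\T\otimes I)E_i(u_i\otimes I).
\]
Write a unit eigenvector of $\Theta$, with eigenvalue $x$, as $y=\sum_ju_j\otimes w_j$. Then
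\[
|(xI-S)y|^2\ge\tfrac12\sum_j(x-x_j)^2|w_j|^2.
\]
If $x$ lies in no interval, the right side is at least $\rho^2/3$. If $x$ lies in the $i$th interval, it is at least $\frac{\rho^2}2\sum_{j\ne i}|w_j|^2\ge\frac{\rho^2}3|(I-P_i)y|^2$. By \eqref{eq:Deig},
\begin{equation}\label{eq:rig}
\D(\Theta)\ge\frac{\rho^2}6\Big(\tau(\Theta E_0)+\sum_ie_i\Big).
\end{equation}

We have $0\preceq T_i\preceq I$ and $\tau(E_i)=\tau(T_i)+e_i$. For $ij\in\mathcal E$, the relation $E_iE_j=0$ gives
\[
E_iP_iP_jE_j=E_i(P_i-I)P_jE_j+E_i(P_j-I)E_j.
\]
It follows that
\[
\frac{\tau(T_iT_j)}{4M^2}=\|E_iP_iP_jE_j\|_2^2\le2(e_i+e_j).
\]
Lemma~\ref{lem:pack} now gives $\sum_{i\ge1}\tau(E_i)\le\nu-\gamma+25M^3\sum_ie_i$. Hence
\[
\tau(\Theta)\le(1+2\zeta)\sum_{i\ge1}\tau(E_i)+\tau(\Theta E_0)\le\nu-\frac\gamma2+50M^3\Big(\tau(\Theta E_0)+\sum_ie_i\Big),
\]
and \eqref{eq:rig} completes the proof of (b).

(c) If $x<4$, then $x^2+x^3\le80$. If $x\ge4$, then $|(xI-S)y|\ge x/2$, so $x^2+x^3\le8x|(xI-S)y|^2$. Sum over the eigenbasis and use \eqref{eq:Deig}.
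\end{IEEEproof}

\section{Uncomputability for Two Base-Stations}\label{app:main}

\begin{prop}\label{prop:red}
From a graph $\mathcal G$ one can compute, in polynomial time, a rational network with $M=3\nu$ antennas and rational numbers $R_-$ and $\delta\ge M^{-O(1)}$ with the following properties.
\begin{itemize}
\item[(a)] If (Y) holds, then $R_n^G\ge R_-+\delta$ for some $n$. If $\mathcal G$ is $3$-colorable, this holds with $n=1$.
\item[(b)] If (N$_n$) holds, then $I(X;Y_1,W|Q)\le nR_-$ for every $n$-letter input and every randomized function $W$ of $(Y_2,Q)$ with $\E|X|^2\le nP$ and $I(Y_2;W|X,Q)\le nC_2$.
\end{itemize}
\end{prop}

\begin{IEEEproof}
Let $\beta=\beta_0/(M\kappa)$, where $\beta_0$ is a sufficiently small absolute rational constant. Put $\eta=\beta^{16}$ and $t=\nu-\gamma/4$. Consider the network \eqref{eq:family} with
\begin{gather*}
H=\Big(I+\frac{2\beta}3(S+S^\T)\Big)^{1/4},\qquad A=H^{-1}\Big(I-\frac{\beta^2}3S^\T S\Big)H^{-1},\\
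P=\tr A+\beta t,\qquad C_1=M/\eta,\qquad C_2=\beta t/2.
\end{gather*}
Both $H$ and $A$ equal $I+O(\beta)$, so Section~\ref{sec:gauss} applies. The entries are made rational at the end of the proof.

\emph{An exact identity.} Let $\Gamma=H^2$. Then
\[
\tau(J(B)^2)=\tr A^2+2\Phi(B),\qquad \Phi(B)=\tau(BHAH)+\tfrac12\tau(B\Gamma B\Gamma).
\]
Also $\tau(B\Gamma B\Gamma)=\tau(B^2\Gamma^2)-\frac12\|B\Gamma-\Gamma B\|_2^2$. Substitute the definitions of $HAH$ and $\Gamma^2=H^4$, and write $B=\beta\Theta$. By \eqref{eq:D},
\begin{equation}\label{eq:key}
\Phi(B)=\tilde c(B)-\frac{\beta^3}3\D(\Theta)-\frac14\|B\Gamma-\Gamma B\|_2^2,\qquad \tilde c(B):=\tau\Big(B+\frac{B^2}2+\frac{B^3}3\Big)\le c(B).
\end{equation}
Define the reference rate
\[
R_*=\frac\eta2P+\frac{\eta^2}4\tr A^2+\frac{\eta^2}2\beta t.
\]

\emph{Lower bound.} Suppose that (Y) holds. Take $\Theta_0$ from Lemma~\ref{lem:gadget}(a) with $\D(\Theta_0)\le\beta$. Then $c(\beta\Theta_0)\ge\beta\nu>\beta t$. Let $\Theta$ be a direct sum, along the time axis, of copies of $\Theta_0$ and of zero blocks. This multiplies $c$ and $\D$ by any prescribed rational factor in $(0,1)$. Choose the factor so that $B=\beta\Theta$ satisfies
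\begin{equation}\label{eq:budget}
\beta t-2\beta^4\le c(B)\le\beta t-\beta^4.
\end{equation}
Since $B=O(\beta)$ and $\Gamma=I+O(\beta)$, we have
\[
c(B)-\tilde c(B)=O(M\beta^4),\qquad B\Gamma-\Gamma B=O(\beta^2),\qquad \tau(B\Gamma)=c(B)+O(M\beta^2).
\]
Thus \eqref{eq:key} gives $\Phi(B)\ge\beta t-O(M\beta^4)$. In Proposition~\ref{prop:ach} we have $s=(\beta t-\tau(B\Gamma))/M=O(\beta^2)$. By \eqref{eq:budget}, the fronthaul condition of that proposition holds even with $C_2-\beta^4/4$ in place of $C_2$. Hence, at the block length $n$ of $\Theta$,
\begin{equation}\label{eq:yes}
R_n^G\ge R_*-O(M\beta^4\eta^2).
\end{equation}
If $\mathcal G$ is $3$-colorable, $\Theta_0$ has block length one. The input covariance and the quantizers are then block diagonal in time. The scheme is a time-sharing of two single-letter Gaussian schemes, so \eqref{eq:yes} holds for $R_1^G$.

\emph{Upper bound.} Suppose that (N$_n$) holds. By Lemma~\ref{lem:gadget}(b) and (c), every $B=\beta\Theta\succeq0$ satisfies
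\[
\tilde c(B)\le\beta\tau(\Theta)+\beta^2\tau(\Theta^2+\Theta^3)\le\beta\Big(\nu-\frac\gamma2+80M\beta\Big)+2\beta\kappa\D(\Theta)\le\beta\Big(t-\frac\gamma8\Big)+2\beta\kappa\D(\Theta).
\]
Let $\lambda=\beta^2/(6\kappa)$, so that $2\beta\kappa\lambda=\beta^3/3$. Apply the last bound to the part $\lambda\tilde c(B)$ of $\tilde c(B)$ in \eqref{eq:key}. The terms in $\D(\Theta)$ cancel, leaving
\[
\Phi(B)\le(1-\lambda)c(B)+\lambda\beta(t-\gamma/8).
\]
The random matrix of Theorem~\ref{thm:converse} has $\E\,c(B)\le2C_2=\beta t$. Therefore $\E\,\Phi(B)\le\beta t-\gamma\beta^3/(48\kappa)$. Since $P\le3M$ and $\eta^{1/4}=\beta^4$, inequality \eqref{eq:conv} gives
\begin{equation}\label{eq:no}
\tfrac1nI(X;Y_1,W|Q)\le R_*-\frac{\gamma\beta^3\eta^2}{96\kappa}+O(M\beta^4\eta^2).
\end{equation}

\emph{Rounding.} Replace $H_\ell$ by a rational $\tilde H_\ell$ with $\tilde H_\ell^\T\tilde H_\ell\preceq H_\ell^2$ and $\|\tilde H_\ell-H_\ell\|\le\eta^3$. Replace $P$ by a rational $\tilde P\in[P-\eta^3,P]$. The new outputs are degraded versions of the old ones. Absorbing the degradation at BS 2 into $W$ does not increase the fronthaul term, so \eqref{eq:no} still holds. In the Gaussian scheme, keep the quantizers and scale $K$ by $\tilde P/P$. The fronthaul estimates in Proposition~\ref{prop:ach} remain valid, and the rate changes by $O(M\eta^3)$. So \eqref{eq:yes} still holds.

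Finally, $M\beta^4=\beta_0\beta^3/\kappa$. Put $\delta=\gamma\beta^3\eta^2/(384\kappa)$. For small enough $\beta_0$, the error terms in \eqref{eq:yes} and \eqref{eq:no} are at most $\delta/2$. Any rational $R_-\in[R_*-3\delta,R_*-2\delta]$ then satisfies (a) and (b). All parameters are bounded by polynomials in $M$ and are needed only to inverse polynomial accuracy, so the construction takes polynomial time.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:CM} and then Proposition~\ref{prop:red}. If the machine halts, then $\Ccap\ge R_-+\delta$ by Proposition~\ref{prop:cf}.

Suppose that it does not halt. Every code of length $n$ has $I(Y_2;W_2|X)\le H(W_2)\le nC_2$. Since (N$_n$) holds for every $n$,
\[
I(X;W_1,W_2)\le I(X;Y_1,W_2)\le nR_-.
\]
Fano's inequality gives $\Ccap\le R_-$, for any value of $C_1$. Output the $k$-fold network with $k=\lceil1/\delta\rceil$, and $R=kR_-$.
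\end{IEEEproof}

\section{Proofs of the Corollaries}\label{app:cor}

\begin{IEEEproof}[Proof of Corollary~\ref{cor:gap}]
Given a machine, construct the network of Proposition~\ref{prop:red} and search for a $k$ with $2f(kM)<k\delta$. An approximation to within $f(kM)$ for the $k$-fold network would decide whether the machine halts. For the second statement, a listed upper bound would fall below $R+1$ in Theorem~\ref{thm:main} exactly when the machine does not halt. The non-halting machines would then be recursively enumerable, which is false.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Corollary~\ref{cor:relay}]
In the network of Proposition~\ref{prop:red}, let the destination observe $Y_1$ and let the relay observe $Y_2$. Give the destination one more antenna that hears only the relay. Choose a rational signal-to-noise ratio for this Gaussian link so that its capacity lies in $[C_2-\beta^4/4,C_2]$. The result is a three-node Gaussian MIMO relay channel.

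The lower bound \eqref{eq:yes} is achieved by sending the quantization index with a channel code. For the upper bound, let $W$ be the block received on the extra antenna. It is a randomized function of $Y_2$ with $I(Y_2;W|X)\le nC_2$, so Proposition~\ref{prop:red}(b) applies. Pass to the $k$-fold channel as before.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Corollary~\ref{cor:cf}]
By \eqref{eq:cf1}, \eqref{eq:cf2} with $\mathcal S=\emptyset$, and Proposition~\ref{prop:red}(b), property (N$_n$) implies $R_n\le R_-$.

(a) For a given machine, let $k=\lceil1/\delta\rceil$. The statement that (N$_m$) holds for all $m\le kf(kM)$ is a first-order sentence over the reals, so it is decidable by Tarski's theorem. It is true for every non-halting machine. Since halting is undecidable, it is also true for some halting machine. For that machine, the $k$-fold network has capacity at least $kR_-+1$. For $n\le f(kM)$, its $n$-letter compress-and-forward rate is $kR_{kn}\le kR_-$.

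(b) If $\mathcal G$ is $3$-colorable, then $R_1\ge R_1^G\ge R_-+\delta$. Otherwise (N$_1$) holds, and $R_1^G\le R_1\le R_-$. Since $3$-colorability is NP-hard and $\delta\ge M^{-O(1)}$, the claim follows.
\end{IEEEproof}

\begin{thebibliography}{99}
\bibitem{ZXYC} Y.~Zhou, Y.~Xu, W.~Yu, and J.~Chen, ``On the optimal fronthaul compression and decoding strategies for uplink cloud radio access networks,'' \emph{IEEE Trans. Inf. Theory}, vol.~62, no.~12, 2016.
\bibitem{SSSK} A.~Sanderovich, S.~Shamai, Y.~Steinberg, and G.~Kramer, ``Communication via decentralized processing,'' \emph{IEEE Trans. Inf. Theory}, vol.~54, no.~7, 2008.
\bibitem{SSPS} A.~Sanderovich, O.~Somekh, H.~V. Poor, and S.~Shamai, ``Uplink macro diversity of limited backhaul cellular network,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, no.~8, 2009.
\bibitem{AZCS} I.~Estella Aguerri, A.~Zaidi, G.~Caire, and S.~Shamai, ``On the capacity of cloud radio access networks with oblivious relaying,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, no.~7, 2019.
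\bibitem{ADT} A.~S. Avestimehr, S.~N. Diggavi, and D.~N.~C. Tse, ``Wireless network information flow: A deterministic approach,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, no.~4, 2011.
\bibitem{NNC} S.~H. Lim, Y.-H. Kim, A.~El Gamal, and S.-Y. Chung, ``Noisy network coding,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, no.~5, 2011.
\bibitem{GHK} S.~Ganguly, S.-E. Hong, and Y.-H. Kim, ``On the capacity regions of cloud radio access networks with limited orthogonal fronthaul,'' arXiv:1912.04483.
\bibitem{CO} T.~A. Courtade and A.~\"Ozg\"ur, ``Approximate capacity of Gaussian relay networks: Is a sublinear gap to the cutset bound plausible?'' in \emph{Proc. IEEE ISIT}, 2015.
\bibitem{WO} X.~Wu and A.~\"Ozg\"ur, ``Cut-set bound is loose for Gaussian relay networks,'' \emph{IEEE Trans. Inf. Theory}, vol.~64, no.~2, 2018.
\bibitem{WBO} X.~Wu, L.~P. Barnes, and A.~\"Ozg\"ur, ``\,`The capacity of the relay channel': Solution to Cover's problem in the Gaussian case,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, no.~1, 2019.
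\bibitem{LO} J.~Liu and A.~\"Ozg\"ur, ``Capacity upper bounds for the relay channel via reverse hypercontractivity,'' \emph{IEEE Trans. Inf. Theory}, vol.~66, no.~9, 2020.
\bibitem{EGN} A.~El Gamal, A.~Gohari, and C.~Nair, ``A strengthened cutset upper bound on the capacity of the relay channel and applications,'' \emph{IEEE Trans. Inf. Theory}, vol.~68, no.~8, 2022.
\bibitem{BWO} Y.~Bai, X.~Wu, and A.~\"Ozg\"ur, ``Information constrained optimal transport: From Talagrand, to Marton, to Cover,'' \emph{IEEE Trans. Inf. Theory}, vol.~69, no.~4, 2023.
\bibitem{WOPS} X.~Wu, A.~\"Ozg\"ur, M.~Peleg, and S.~Shamai, ``New upper bounds on the capacity of primitive diamond relay channels,'' in \emph{Proc. IEEE ITW}, 2019.
\bibitem{GLL} D.~G\"und\"uz, Y.~Liu, and Y.~Liu, ``An improved upper bound on the capacity of the primitive diamond relay channel,'' arXiv:2610.12034, 2026.
\bibitem{Li} C.~T. Li, ``Undecidability of network coding, conditional information inequalities, and conditional independence implication,'' \emph{IEEE Trans. Inf. Theory}, vol.~69, no.~6, 2023.
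\bibitem{BSP} H.~Boche, R.~F. Schaefer, and H.~V. Poor, ``Shannon meets Turing: Algorithmic computability of the capacities of finite-state channels,'' \emph{Commun. Inf. Syst.}, vol.~20, 2020.
\bibitem{BMZ} A.~Bhattacharyya, A.~Mehta, and Y.~Zhao, ``On the undecidability of quantum channel capacities,'' arXiv:2601.22471, 2026.
\bibitem{LALS} F.~Leditzky, M.~A. Alhejji, J.~Levin, and G.~Smith, ``Playing games with multiple access channels,'' \emph{Nature Commun.}, vol.~11, 2020.
\bibitem{CM} E.~Culf and K.~Mastel, ``RE-completeness of entangled constraint satisfaction problems,'' arXiv:2410.21223.
\bibitem{Harris} S.~J. Harris, ``Approximate quantum 3-colorings of graphs and the quantum Max 3-Cut problem,'' arXiv:2412.19405.
\bibitem{MIP} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen, ``$\mathsf{MIP}^*=\mathsf{RE}$,'' arXiv:2001.04383.
\bibitem{MSSV} L.~Man\v{c}inska, P.~Spaas, T.~Spirig, and M.~Vernooij, ``Gap-preserving reductions and RE-completeness of independent set games,'' arXiv:2505.05253.
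\bibitem{Tal} M.~Talagrand, ``Transportation cost for Gaussian and other product measures,'' \emph{Geom. Funct. Anal.}, vol.~6, 1996.
\bibitem{Rioul} O.~Rioul, ``Yet another proof of the entropy power inequality,'' \emph{IEEE Trans. Inf. Theory}, vol.~63, no.~6, 2017.
\bibitem{Verdu} S.~Verd\'u, ``Spectral efficiency in the wideband regime,'' \emph{IEEE Trans. Inf. Theory}, vol.~48, no.~6, 2002.
\bibitem{CJW} V.~R. Cadambe, S.~A. Jafar, and C.~Wang, ``Interference alignment with asymmetric complex signaling: Settling the H{\o}st-Madsen--Nosratinia conjecture,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, no.~9, 2010.
\bibitem{CEG} T.~M. Cover and A.~El Gamal, ``Capacity theorems for the relay channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~25, no.~5, 1979.
\bibitem{Janson} S.~Janson, \emph{Gaussian Hilbert Spaces}. Cambridge Univ. Press, 1997.
\bibitem{KPS} S.-J. Kim, V.~Paulsen, and C.~Schafhauser, ``A synchronous game for binary constraint systems,'' \emph{J. Math. Phys.}, vol.~59, 2018.
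\end{thebibliography}

\end{document}
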